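\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{remark}[theor]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\allowdisplaybreaks

\title{Convolution of measures and the $T(1)$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, using the stability of the sharp Young inequality at every scale, that any smooth odd singular integral operator of dimension $s$ is bounded on $L^2(\mu*\nu)$ when $\mu$ and $\nu$ are finite measures with growth of order $s$. No rectifiability, doubling or testing condition is assumed. It follows that the sum of two planar compact sets of positive length is never removable for bounded analytic functions.
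\end{abstract}

\maketitle

\section{Introduction}

Our aim in this note is to exhibit a large class of measures for which the hypotheses of the $T(1)$ theorem hold automatically, and to draw the consequences for analytic capacity.

M.~Christ \cite{C1} introduced the local $T(b)$ theorem with analytic capacity in mind. Its hypotheses were weakened in \cite{AHMTT} for a dyadic model, then by Auscher and Yang \cite{AY} and by Hyt\"onen and Nazarov \cite{HN} for standard kernels. Non-homogeneous theorems of this type \cite{D,NTV} are behind the solution of Painlev\'e's problem by X.~Tolsa \cite{T2}. All of them start from functions on which the operator is known to behave well. Finding such functions on a given set is a geometric problem, and this is what concerns us here.

Let us fix the setting. For a real number $0<s<d$, let $\M_s$ be the set of finite positive measures on $\RR^d$ with $\mu(B(x,r))\le r^s$ for all $x$ and $r$. We write $\|\mu\|$ for the total mass. A \emph{kernel of dimension $s$} is an odd function $K\in C^2(\RR^d\setminus\{0\})$ with
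$$
|\nabla^kK(x)|\le |x|^{-s-k},\qquad k=0,1,2 .
$$
Given a measure $\lambda$, we say that $T$ is bounded on $L^2(\lambda)$ if the operators
$$
T_\ell f(z)=\int_{|z-z'|>\ell}K(z-z')f(z')\,d\lambda(z')
$$
are bounded uniformly in $\ell>0$, and we call norm of $T$ the supremum of their norms.

Membership in $\M_s$ is far from implying boundedness, as the four-corner Cantor set shows for the Cauchy kernel \cite{Ga}. For an Ahlfors regular measure, the Riesz transform is bounded only if $s$ is an integer \cite{Vi} and the measure is uniformly rectifiable \cite{MMV,NToV,O}. For general measures there is a sufficient condition in terms of Jones' numbers. When $s$ is an integer, set
$$
\beta_\lambda(z,r)^2=\inf_L\frac1{r^s}\int_{B(z,r)}\frac{\dist(z',L)^2}{r^2}\,d\lambda(z'),\qquad
J_s(\lambda)=\iint_0^\infty\beta_\lambda(z,r)^2\,\frac{dr}r\,d\lambda(z),
$$
the infimum being over affine $s$-planes. When $s$ is not an integer, let $J_s(\lambda)$ be the Riesz energy $\iint|z-z'|^{-s}\,d\lambda(z)\,d\lambda(z')$.

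\begin{theor}[\cite{G}, Main Lemma]\label{theor:G}
Assume that $s$ is an integer and that $\sigma\in\M_s$ has compact support. Then, for every kernel of dimension $s$ and every $\ell>0$,
$$
\int|T_\ell1|^2\,d\sigma\le C\big(\|\sigma\|+J_s(\sigma)\big).
$$
\end{theor}

In \cite{G} the integrand of $J_s$ carries the extra factor $r^{-s}\sigma(B(z,r))\le1$, and in that form the estimate can be reversed for the Cauchy kernel \cite{AT}. Our main result is that all such conditions disappear after one convolution.

\begin{theor}\label{theor:main}
Let $0<s<d$ and $\mu,\nu\in\M_s$. For every kernel of dimension $s$, the operator $T$ is bounded on $L^2(\mu*\nu)$, with norm at most $C(\|\mu\|\,\|\nu\|)^{1/2}$. The constant depends only on $d$ and $s$.
\end{theor}

Recall Painlev\'e's inequality $\gamma(E)\le C\HH^1_\infty(E)$ between analytic capacity and Hausdorff content. It cannot be reversed, but it can after one addition.

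\begin{theor}\label{theor:cap}
For all compact sets $E,F$ in the plane,
$$
\gamma(E+F)\ge c\,\big(\HH^1_\infty(E)\,\HH^1_\infty(F)\big)^{1/2}.
$$
The analogous inequality in $\RR^d$, with $\HH^s_\infty$, holds for the Lipschitz harmonic capacity when $s=d-1$, and for the Riesz capacity associated with the kernel $|x|^{-s}$ when $s$ is not an integer.
\end{theor}

Both theorems come from the following geometric estimate.

\begin{theor}\label{theor:J}
Let $0<s<d$ and $\mu,\nu\in\M_s$. Then $J_s(\mu*\nu)\le C(\|\mu\|\,\|\nu\|)^{3/2}$.
\end{theor}

It is well known that convolution smooths a measure unless the measure has some arithmetic structure. The inverse theorems of Hochman \cite{Ho} and Shmerkin \cite{Sh} express this up to an error $2^{\ep m}$ over $m$ scales. For Ahlfors regular measures, a power is gained in the additive energy \cite{DZ,ClT}. But a general measure of $\M_s$ can be close to a lattice on very long ranges of scales, and then no dimension is gained (see \cite{SS} and Remark \ref{rem:sharp}). Theorem \ref{theor:J} therefore requires an inverse theorem whose error does not grow with the number of scales.

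We obtain it by comparing the measures with a model, Gaussian measures, for which Young's inequality is an equality. The Young functional of the measures smoothed at scale $r$ is a bounded monotone function of $r$, so its increments are summable. By Christ's stability theorem \cite{C2}, each increment controls the distance to the model at that scale. The monotonicity is known \cite{CLL,BB}, and the identity we use for the increments is the one behind the induction on scales of \cite{BBBCF}. The local measures of Section \ref{sec:model} are those of Eldan's stochastic localization \cite{E}. The idea of deriving an endpoint estimate from the near equality case of a heat flow monotonicity occurs, for other inequalities, in the work of Stolyarov \cite{Sto}.

Let us say what is not achieved. The main open problem relating $\gamma$ to the size of sets is the remaining half of Vitushkin's conjecture, that positive Favard length implies positive analytic capacity (see \cite{CT,Da,CDD}). We have not been able to settle it. Theorem \ref{theor:cap} gives the conclusion for $E+E$ in place of $E$, and for $E$ itself only in the situation of Remark \ref{rem:group}.

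\section{From a measure to a Gaussian model}\label{sec:model}

We denote by $\N(a,\Gamma)$ the Gaussian density with mean $a$ and covariance $\Gamma$, and set $G_t=\N(0,tI)$. For nonnegative integrable functions we use the Hellinger distance $h(f,g)=\|\sqrt f-\sqrt g\|_2$. It does not increase if we integrate out a variable in both functions, or convolve both with the same probability measure. For probability densities, $h^2\le\|f-g\|_1\le2h$. If $0\le\varphi\le1$ and $h=h(f,g)$, then
\begin{equation}\label{eq:hel}
\int\varphi f\le2\int\varphi g+2h^2,\qquad
\int\varphi f\le\int(\varphi+\varphi^2)g+2h^2,\qquad
\int_{\{f>2g\}}f\le12h^2 .
\end{equation}
The second inequality follows from $f-g=2\sqrt g(\sqrt f-\sqrt g)+(\sqrt f-\sqrt g)^2$, and the other two are immediate. By affine invariance and compactness, the Hellinger and $L^1$ distances between $\N(a,\Gamma)$ and $\N(a',\Gamma')$ are both comparable to
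\begin{equation}\label{eq:gauss}
\min\big(1,\ \|\Gamma^{-1/2}\Gamma'\Gamma^{-1/2}-I\|+|\Gamma^{-1/2}(a-a')|\big).
\end{equation}

Fix a nonzero $\mu\in\M_s$. For $j\in\ZZ$, set
$$
t_j=2^{-j},\qquad r_j=\sqrt{t_j},\qquad u_j=\mu*G_{t_j},\qquad \theta_j=r_j^{d-s}u_j .
$$
The growth condition gives $\theta_j\le C$. For $x\in\RR^d$, let $X$ have law $G_{t_j}(x-X)\,d\mu(X)/u_j(x)$, and let $\rho_{j,x}$ be the law of $\xi=(X-x)/r_j$. This is $\mu$ seen from $x$ at scale $r_j$. For $k\ge1$, set
$$
P_{j,k}(x,y)=G_{t_j-t_{j+k}}(x-y)\frac{u_{j+k}(y)}{u_j(x)},\qquad
\tau_k=\frac1{2^k-1},\qquad p_{j,k,x}=\rho_{j,x}*G_{\tau_k}.
$$
The $P_{j,k}$ are the transition densities of a Markov chain.

\begin{lemma}\label{lemma:bayes}
Let $\xi$ have law $\rho_{j,x}$ and let $Z$ be an independent standard Gaussian vector. Set $\eta=\xi+\sqrt{\tau_k}Z$ and $y=x+(1-2^{-k})r_j\eta$. Then $y$ has density $P_{j,k}(x,\cdot)$ and
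\begin{equation}\label{eq:theta}
\theta_{j+k}(y)=2^{k(s-d)/2}\,\theta_j(x)\,\frac{p_{j,k,x}(\eta)}{G_{1+\tau_k}(\eta)} .
\end{equation}
If $k=1$, the law of $\xi'=\sqrt2(\xi-\eta/2)$ given $\eta$ is $\rho_{j+1,y}$.
\end{lemma}

\begin{proof}
Given $X$, the vector $y$ is Gaussian with mean $X+2^{-k}(x-X)$ and covariance $t_{j+k}(1-2^{-k})I$. Its density is thus $G_{t_j-t_{j+k}}(x-y)G_{t_{j+k}}(y-X)/G_{t_j}(x-X)$. Hence $(X,y)$ has law
$$
u_j(x)^{-1}G_{t_j-t_{j+k}}(x-y)\,G_{t_{j+k}}(y-X)\,d\mu(X)\,dy .
$$
This gives the first and last assertions. Writing the density of $y$ in the variable $\eta$ gives \eqref{eq:theta}.
\end{proof}

We now attach a Gaussian to each $(j,x)$. Let $N\ge2$ be an integer depending only on $d$ and $s$, to be chosen in Lemma \ref{lemma:dim}. Choose a vector $\bar\xi$ and a matrix $\Sigma\ge0$ which minimize
$$
\ep=h\big(p_{j,N,x},\,\N(\bar\xi,\Sigma+\tau_NI)\big)^2 .
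$$
The minimum exists because this continuous function of $(\bar\xi,\Sigma)$ is less than $2$ and tends to $2$ at infinity. The choice can be made measurably in $x$. By convolution,
\begin{equation}\label{eq:eps}
h\big(p_{j,k,x},\,\N(\bar\xi,\Sigma+\tau_kI)\big)^2\le\ep,\qquad1\le k\le N .
\end{equation}
Set $H=(I+\Sigma)^{-1}$, so that $0<H\le I$. Let $\Pi$ be the spectral projection of $H$ for the interval $(3/4,1]$, and
$$
n=\dim\ker\Pi,\qquad \Delta=\|H-\tfrac12(I+\Pi)\|,\qquad w=\ep+\Delta^2 .
$$
Thus $\Delta$ is the largest distance from an eigenvalue of $H$ to $\{1/2,1\}$. All these objects are functions of $(j,x)$, and we often omit the arguments. If $\mu$ were Lebesgue measure on a plane, we would have $w=0$, $n$ would be its dimension and $\Pi$ the projection onto its normal space.

If $s$ is not an integer, set $\Pi_j^*(x)=I$. If $s$ is an integer, let $\Pi_j^*(x)$ be $\Pi$ when $n=s$, and a fixed orthogonal projection of rank $d-s$ otherwise. The central estimate is the following.

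\begin{theor}\label{theor:four}
Let $\mu_1,\dots,\mu_4\in\M_s$ be nonzero and let $\Pi_j^*$ be associated with $\mu_1$. Write $S=X_1+\dots+X_4$. Then
\begin{equation}\label{eq:four}
\sum_{j\in\ZZ}\frac1{r_j^{s+d+2}}\int_{|S|\le r_j}\int_{B(X_1,r_j)}|\Pi_j^*(x)S|^2\,dx\prod_{i=1}^4d\mu_i(X_i)\le C\prod_{i=1}^4\|\mu_i\|^{3/4}.
\end{equation}
\end{theor}

We postpone the proof to Section \ref{sec:proof}. The reason for allowing four different measures, with projections that depend only on the first, is that the estimate can then be summed. This is needed to localize it.

\section{Application to singular integral operators}

Theorem \ref{theor:J} is the case of a single term in the next statement.

\begin{prop}\label{prop:sum}
Let $\lambda=\sum_k\mu_k*\nu_k$ with $\mu_k,\nu_k\in\M_s$. Then
$$
J_s(\lambda)\le C\Big(\sum_k(\|\mu_k\|\,\|\nu_k\|)^{3/4}\Big)^2 .
$$
\end{prop}

\begin{proof}
Let $I_{k,l}$ be the left side of \eqref{eq:four} for $\mu_k$, $\nu_k$ and the reflections of $\mu_l$, $\nu_l$ in the origin. Then $S=z-z'$, where $z=X_1+X_2$ and $z'=-X_3-X_4$ are distributed according to $\mu_k*\nu_k$ and $\mu_l*\nu_l$. It suffices to see that $J_s(\lambda)\le C\sum_{k,l}I_{k,l}$.

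If $s$ is not an integer, this is because $|S|^{-s}\le C\sum_{r_j\ge|S|}r_j^{-s-2}|S|^2$ for $S\ne0$, and the measures have no atoms. If $s$ is an integer, then $J_s(\lambda)\le C\sum_j\int\beta_\lambda(z,r_j)^2\,d\lambda(z)$. In the part of this integral coming from $\mu_k*\nu_k$, test $\beta_\lambda(z,r_j)$ with the plane $z+\ker\Pi_j^*(x)$ associated with $\mu_k$, and average over $x\in B(X_1,r_j)$.
\end{proof}

We use the non-homogeneous $T(1)$ theorem \cite{NTV,T1} in this form.

\begin{theor}\label{theor:T1}
Let $\sigma\in\M_s$ and let $K$ be a kernel of dimension $s$. Assume that
\begin{equation}\label{eq:test}
\int_R|T_\ell\one_R|\,d\sigma\le C\sigma(3R)
\end{equation}
for all cubes $R$ and all $\ell>0$. Then $T$ is bounded on $L^2(\sigma)$, with a norm depending only on $d$, $s$ and $C$.
\end{theor}

Indeed, weak boundedness is automatic for an odd kernel. Moreover, the oscillation on $R$ of $T_\ell\one_{\RR^d\setminus2R}$ is bounded, so \eqref{eq:test} shows that the mean deviation of $T_\ell1$ on $R$ is at most $C\sigma(6R)/\sigma(R)$. This is the BMO condition of \cite{NTV,T1}.

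\begin{proof}[Proof of Theorem \ref{theor:main}]
Set $\lambda=\mu*\nu$, $\mathsf m=(\|\mu\|\,\|\nu\|)^{1/2}>0$ and $\sigma=\lambda/\mathsf m$. Since $\lambda(B(z,r))\le\min(\|\mu\|,\|\nu\|)r^s$, we have $\sigma\in\M_s$.

Given a cube $R$, partition $\RR^d$ into half-open cubes $R_k$ of the same size. Let $\mu_k=\mu|_{R_k}$, $\nu_k=\nu|_{R-R_k}$ and $\lambda_R=\sum_k\mu_k*\nu_k$. Then $\lambda|_R\le\lambda_R\le\lambda|_{3R}$, and the sets $R-R_k$ have bounded overlap. By Proposition \ref{prop:sum} and the Cauchy--Schwarz inequality, used twice,
$$
J_s(\lambda|_R)\le J_s(\lambda_R)\le C\sum_k\|\mu_k\|\,\|\nu_k\|\ \sum_k(\|\mu_k\|\,\|\nu_k\|)^{1/2}\le C\,\mathsf m\,\lambda(3R).
$$
In other words, $J_s(\sigma|_R)\le C\sigma(3R)$. If $s$ is not an integer, this gives \eqref{eq:test} by the size condition on $K$. If $s$ is an integer, it gives \eqref{eq:test} by Theorem \ref{theor:G} applied to $\sigma|_R$. Hence $T$ has norm at most $C$ on $L^2(\sigma)$, that is, at most $C\mathsf m$ on $L^2(\lambda)$.
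\end{proof}

\begin{proof}[Proof of Theorem \ref{theor:cap}]
By Frostman's lemma, $E$ and $F$ carry measures $\mu,\nu\in\M_s$ with $\|\mu\|\ge c\HH^s_\infty(E)$ and $\|\nu\|\ge c\HH^s_\infty(F)$. The measure $\sigma$ above is carried by $E+F$ and has mass $\mathsf m$. Now a compact set which carries a measure $\sigma\in\M_1$ for which the Cauchy transform has norm at most $C$ on $L^2(\sigma)$ has analytic capacity at least $c\|\sigma\|$ \cite[Chapter 4]{T3}. The same holds for the Riesz transform of dimension $d-1$ and the Lipschitz harmonic capacity \cite{V}. Finally, if $s$ is not an integer, the Riesz capacity of $E+F$ is at least $\|\lambda\|^2/J_s(\lambda)\ge c\,\mathsf m$ by Theorem \ref{theor:J}.
\end{proof}

\begin{remark}\label{rem:group}
Assume that $E+E$ is covered by $k$ translates of $E$. By the semiadditivity of $\gamma$ \cite{T2}, we get $\HH^1_\infty(E)\le Ck\,\gamma(E)$. So such a set is removable if and only if it has zero length. Since the Favard length is at most $C\HH^1_\infty(E)$, the open half of Vitushkin's conjecture holds for these sets.
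\end{remark}

\begin{remark}
When $s$ is not an integer, Theorem \ref{theor:J} with $\mu=\nu$ reads
$$
\int_{\RR^d}|\widehat\mu(\omega)|^4\,|\omega|^{s-d}\,d\omega\le C\|\mu\|^3,\qquad\mu\in\M_s .
$$
With the exponent $2$, only the integral over each dyadic annulus is bounded \cite{Str}. The inequality fails when $s$ is an integer, as a piece of an $s$-plane shows. The same example shows that oddness cannot be dropped from Theorem \ref{theor:main}.
\end{remark}

\section{Proof of Theorem \ref{theor:four}}\label{sec:proof}

Let $\V=\{(x_1,\dots,x_4)\in(\RR^d)^4:\ x_1+\dots+x_4=0\}$, with the measure $dx_1dx_2dx_3$, and
$$
\Lambda(f_1,\dots,f_4)=\int_\V\prod_if_i(x_i)=\int_{\RR^d}\prod_i\widehat{f_i} .
$$
Let $\mathbf A\le1$ be the norm of the Fourier transform from $L^{4/3}(\RR^d)$ to $L^4(\RR^d)$. It is attained by Gaussians \cite{Be}. With $A=\mathbf A^4$, we therefore have
\begin{equation}\label{eq:young}
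|\Lambda(f_1,\dots,f_4)|\le A\prod_i\|f_i\|_{4/3},
\end{equation}
with equality when all the $f_i$ are equal to $G_t^{3/4}$. Christ's theorem \cite[Theorem 1.1]{C2} states that, for some $c>0$ and all $f$ with $\|f\|_{4/3}=1$,
\begin{equation}\label{eq:christ}
\|\widehat f\,\|_4\le\mathbf A-c\inf_g\|f-g\|_{4/3}^2 .
\end{equation}
The infimum is over the functions $g(x)=be^{-q(x)+v\cdot x}$, where $q$ is a positive definite real quadratic form, $b\in\mathbb C$ and $v\in\mathbb C^d$. We need the following consequence.

\begin{lemma}\label{lemma:stab}
Let $p_1,\dots,p_4$ be probability densities with $\Lambda(p_1^{3/4},\dots,p_4^{3/4})=A(1-\delta)$.

{\rm(a)} The $i$-th marginal $\tilde p_i$ of the function $A^{-1}\prod_lp_l(x_l)^{3/4}$ on $\V$ satisfies $h(p_i,\tilde p_i)^2\le4\delta$.

{\rm(b)} There are $\Gamma>0$ and $a_1,\dots,a_4$ with $\sum a_i=0$ such that $h(p_i,\N(a_i,\Gamma))^2\le C\delta$ for each $i$.
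\end{lemma}

\begin{proof}
Set $f_i=p_i^{3/4}$ and $k_1(x)=A^{-1}(f_2*f_3*f_4)(-x)$. Then $\tilde p_1=f_1k_1$ has integral $1-\delta$, and $\|k_1\|_4\le1$ by \eqref{eq:young}. For $a,b\ge0$ we have $3a^4+b^4-4a^3b\ge(a^2-b^2)^2$. Taking $a=p_1^{1/4}$, $b=k_1$ and integrating,
\begin{equation}\label{eq:amgm}
\|\sqrt{p_1}-k_1^2\|_2^2\le4\delta .
\end{equation}
As $\sqrt{\tilde p_1}$ lies between $\sqrt{p_1}$ and $k_1^2$, this proves (a).

For (b) we may assume that $\delta$ is small. By H\"older's inequality, $\|\widehat{f_i}\|_4\ge\mathbf A(1-\delta)$. So \eqref{eq:christ} provides $g_i$ with $\|f_i-g_i\|_{4/3}\le C\sqrt\delta$. Replacing $g_i$ by $|g_i|$ and normalizing, we may take $g_i=\N(b_i,\Gamma_i)^{3/4}$. Then $\|p_i-\N(b_i,\Gamma_i)\|_1\le C\sqrt\delta$.

By \eqref{eq:young} again, $k_1$ is within $C\sqrt\delta$ in $L^4$ of $A^{-1}(g_2*g_3*g_4)(-x)$. This function is a multiple of the fourth root of
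$$
\gamma_1=\N\big(-b_2-b_3-b_4,\ \tfrac13(\Gamma_2+\Gamma_3+\Gamma_4)\big).
$$
With \eqref{eq:amgm} we get $h(p_1,\gamma_1)\le C\sqrt\delta$, and likewise for the other indices. Hence $\gamma_i$ and $\N(b_i,\Gamma_i)$ are within $C\sqrt\delta$ in $L^1$. Let $\Gamma=\frac14\sum\Gamma_i$ and $b=\frac14\sum b_i$. By \eqref{eq:gauss}, $\Gamma_i$ lies between $(1\pm C\sqrt\delta)\frac13(4\Gamma-\Gamma_i)$, hence between $(1\pm C\sqrt\delta)\Gamma$, and $|\Gamma^{-1/2}b|\le C\sqrt\delta$. Thus $h(\gamma_i,\N(b_i-b,\Gamma))\le C\sqrt\delta$, and we take $a_i=b_i-b$.
\end{proof}

We apply this at every scale. Set $Q=\prod_i\|\mu_i\|^{3/4}$. A superscript $i$ indicates an object of Section \ref{sec:model} associated with $\mu_i$, evaluated at $x_i$ when $x\in\V$. Define
$$
M_j(x)=\prod_iu_j^i(x_i)^{3/4},\qquad q_j=\int_\V M_j,\qquad \mathcal G_t(x)=A^{-1}\prod_iG_t(x_i)^{3/4}.
$$
By \eqref{eq:young}, $q_j\le Q$. The function $\mathcal G_t$ is a Gaussian probability density on $\V$, and its four marginals are equal to $G_t$. For $x,y\in\V$ we have the identity
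\begin{equation}\label{eq:ball}
M_j(x)\,A^{-1}\prod_iP^i_{j,k}(x_i,y_i)^{3/4}=\mathcal G_{t_j-t_{j+k}}(x-y)\,M_{j+k}(y).
\end{equation}
Let $1-\delta_{j,k}(x)$ be the integral over $y\in\V$ of $A^{-1}\prod_iP^i_{j,k}(x_i,y_i)^{3/4}$. Then $0\le\delta_{j,k}\le1$ by \eqref{eq:young}. Integrating \eqref{eq:ball} in $x$ and $y$ gives $\int\delta_{j,k}M_j=q_j-q_{j+k}$. Therefore
\begin{equation}\label{eq:delta}
\sum_j\int_\V\delta_{j,k}M_j\le kQ .
\end{equation}

Apply Lemma \ref{lemma:stab} (b) to the densities $P^i_{j,N}(x_i,\cdot)$, and pass to the variable $\eta$ of Lemma \ref{lemma:bayes}. Since $\sum x_i=0$, we obtain $\Gamma$ and $a_i$ with
\begin{equation}\label{eq:common}
\sum_ia_i=0,\qquad h\big(p^i_{j,N,x_i},\N(a_i,\Gamma)\big)^2\le C\delta,\qquad\delta=\delta_{j,N}(x).
\end{equation}
The characteristic function of $p^i_{j,N,x_i}$ is at most $e^{-1/2}$ in modulus on the sphere $|\omega|=\tau_N^{-1/2}$. Comparing it with that of $\N(a_i,\Gamma)$ shows that $\Gamma\ge(1-C\sqrt\delta)\tau_NI$. If $\delta$ is small, we may thus raise the eigenvalues of $\Gamma$ that are less than $\tau_N$ to $\tau_N$, and keep \eqref{eq:common}. In all cases,
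\begin{equation}\label{eq:epsdelta}
\ep^i\le C\delta_{j,N}(x).
\end{equation}

\medskip

In the next four lemmas we work with one of the four measures, say the first, and we drop the superscript. Let $m_j$ be the corresponding marginal of $M_j$, a function on $\RR^d$ with integral $q_j$. For functions $f_j(x)\ge0$, write
$$
\langle f\rangle=\sum_j\int f_j\,m_j,\qquad (P_kf)_j(x)=\int P_{j,k}(x,y)f_{j+k}(y)\,dy .
$$
By \eqref{eq:delta} and \eqref{eq:epsdelta}, $\langle\ep\rangle\le CQ$.

The marginal of \eqref{eq:ball} in $(x_1,y_1)$ is the function
$$
\pi_{j,k}(x,y)=G_{t_j-t_{j+k}}(x-y)\,m_{j+k}(y)
$$
on $\RR^d\times\RR^d$. Its second marginal is $m_{j+k}$, and its first marginal is at most $m_j$. Lemma \ref{lemma:stab} (a), integrated against $M_j$, gives
\begin{equation}\label{eq:couple}
\sum_jh\big(\pi_{j,k}(x,y),\,m_j(x)P_{j,k}(x,y)\big)^2\le4kQ .
\end{equation}
In particular, by \eqref{eq:hel},
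\begin{equation}\label{eq:shift}
\langle P_kf\rangle\le2\langle f\rangle+8kQ\|f\|_\infty .
\end{equation}
When we telescope or absorb sums below, we first restrict them to a finite range of $j$. Shifting that range by $k$ changes the sum of a bounded function by at most $CkQ$, because $q_j\le Q$.

We begin by showing that the Gaussians of two consecutive scales are compatible. Fix $(j,x)$ and let $\xi,\eta,y,\xi'$ be as in Lemma \ref{lemma:bayes} with $k=1$, so that $\eta=\xi+Z$. Primes on $\bar\xi,H,\Pi,n,\Delta,w$ indicate their values at $(j+1,y)$. Set
$$
\widehat H=(3I-2H)^{-1},\qquad \hat\xi=\sqrt2\,\big(\bar\xi+(I-H)(\eta-\bar\xi)-\eta/2\big),
$$
$$
e=\min\big(1,\ \|H'-\widehat H\|+|\bar\xi'-\hat\xi|\big).
$$

\begin{lemma}\label{lemma:next}
We have $\EE\,e^2\le C(\ep+P_1\ep)$.
\end{lemma}

\begin{proof}
Write $Z=\sqrt{1/3}\,Z_1+\sqrt{2/3}\,Z_2$ with $Z_1,Z_2$ independent standard Gaussian vectors. The vector $\zeta=\xi+\sqrt{1/3}\,Z_1$ has density $p_{j,2,x}$, and $\eta=\zeta+\sqrt{2/3}\,Z_2$. Also
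$$
\zeta=\tfrac23\eta+\tfrac{\sqrt2}3(\xi'+Z_3),\qquad Z_3=\sqrt{2/3}\,Z_1-\sqrt{1/3}\,Z_2,
$$
and $Z_3$ is a standard Gaussian vector independent of $(\xi,\eta)$. By Lemma \ref{lemma:bayes}, the density of $\xi'+Z_3$ given $\eta$ is $p_{j+1,1,y}$.

Make the same construction with $\xi$ Gaussian of mean $\bar\xi$ and covariance $\Sigma$. Given $\eta$, the vector $\xi$ then has mean $\bar\xi+(I-H)(\eta-\bar\xi)$ and covariance $I-H$. So $\xi'+Z_3$ has density $\N(\hat\xi,\widehat H^{-1})$.

By \eqref{eq:eps} with $k=2$, the two joint densities of $(\zeta,\eta)$ are at Hellinger distance at most $\sqrt\ep$, and so are the two densities of $\eta$. Writing each joint density as a marginal times a conditional density, the triangle inequality gives
$$
\EE\,h\big(p_{j+1,1,y},\N(\hat\xi,\widehat H^{-1})\big)^2\le4\ep .
$$
We conclude with \eqref{eq:eps} at $(j+1,y)$ and \eqref{eq:gauss}, since $I\le\widehat H^{-1}\le3I$.
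\end{proof}

\begin{lemma}\label{lemma:w}
We have $\langle w\rangle\le CQ$ and
\begin{equation}\label{eq:rot}
\EE\,\|\Pi'-\Pi\|^2\le C(w+P_1w).
\end{equation}
\end{lemma}

\begin{proof}
The map $F(b)=(3-2b)^{-1}$ is increasing and $2$-Lipschitz on $[0,1]$, with fixed points $1/2$ and $1$. Let $\psi$ be a primitive of $(2b-1)(b-1)$. Then $F(b)-b=\psi'(b)/(3-2b)$, and $\psi'$ keeps a constant sign between $b$ and $F(b)$. Since $\psi'$ is $3$-Lipschitz,
$$
\psi(F(b))-\psi(b)\ge\tfrac16\psi'(b)^2\ge c\,\dist(b,\{1/2,1\})^2 .
$$
Set $\Psi(H)=\tr\psi(H)$. As $\widehat H=F(H)$, we have $\Psi(\widehat H)\ge\Psi(H)+c\Delta^2$ and $\|\psi'(\widehat H)\|\le C\Delta$. Also $\|H'-\widehat H\|\le e$. Taylor's formula at $\widehat H$ yields
$$
\Psi(H')\ge\Psi(H)+c\Delta^2-C\Delta e-Ce^2\ge\Psi(H)+\tfrac c2\Delta^2-Ce^2 .
$$
This is a pointwise inequality in $(x,y)$. Integrate it against $\pi_{j,1}$ and sum in $j$. Replacing the first marginal of $\pi_{j,1}$ by $m_j$ costs at most $C(q_j-q_{j+1})$, and then the terms in $\Psi$ telescope. By \eqref{eq:hel}, \eqref{eq:couple}, Lemma \ref{lemma:next} and \eqref{eq:shift},
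$$
\sum_j\iint e^2\,\pi_{j,1}\le2\langle\EE\,e^2\rangle+CQ\le CQ .
$$
Hence $\langle\Delta^2\rangle\le CQ$, and so $\langle w\rangle\le CQ$. Finally,
$$
\|\Pi'-\Pi\|\le2(\|H'-H\|+\Delta+\Delta')\le C(e+\Delta+\Delta'),
$$
which gives \eqref{eq:rot}.
\end{proof}

Let $\chi_j(x)$ be the probability that $n_{j+N}(y)\ne n_j(x)$ when $y$ has density $P_{j,N}(x,\cdot)$. Two orthogonal projections of different ranks are at distance $1$. So \eqref{eq:rot} gives $\chi\le C(w+P_1w+\dots+P_Nw)$, and
\begin{equation}\label{eq:chi}
\langle\chi\rangle\le CQ .
\end{equation}
Up to here the growth condition has played no role. We now use it to show that the model has the right dimension wherever the density is not negligible. Set $\vartheta=\theta^{1/4}$.

\begin{lemma}\label{lemma:dim}
If $N$ is large enough, depending on $d$ and $s$, then $\langle\vartheta\one_{n\ne s}\rangle\le CQ$.
\end{lemma}

\begin{proof}
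In this proof $c_0$ and $C_0$ denote constants which do not depend on $N$. Let $\kappa$ be the distance from $s$ to $\ZZ\setminus\{s\}$. Let $\eta$ and $y$ be as in Lemma \ref{lemma:bayes} with $k=N$, and write $p=p_{j,N,x}$, $g=\N(\bar\xi,\Sigma+\tau_NI)$.

Suppose that $w\le w_0$, where $w_0$ is small depending on $N$. Then $\Sigma$ has $n$ eigenvalues in $[1/2,2]$, and the others are at most $2^{-N}$. Therefore $g\le C_02^{N(d-n)/2}$ everywhere, and $g\ge c_02^{N(d-n)/2}$ on a set of $g$-measure $3/4$.

Consider first $f=\vartheta\one_{n<s}$. By \eqref{eq:hel}, $p\ge c_02^{N(d-n)/2}$ on a set of $p$-measure at least $1/4$. Since $G_{1+\tau_N}\le1$, \eqref{eq:theta} shows that $\theta_{j+N}(y)\ge c_02^{N(s-n)/2}\theta_j(x)$ with probability at least $1/4$. If $n<s$ and $N$ is large, we get $P_N\vartheta\ge c_02^{N\kappa/8}\vartheta\ge4\vartheta$. Recall that $\vartheta\le C$, and that $1\le w/w_0$ at the points we have excluded. Hence, at every point,
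$$
f\le\tfrac14P_Nf+C\chi+Cw .
$$
Now \eqref{eq:shift}, \eqref{eq:chi} and Lemma \ref{lemma:w} give $\langle f\rangle\le\frac12\langle f\rangle+CQ$.

Consider next $f=\vartheta\one_{n>s}$. Under $\pi_{j,N}$ and given $y$, the vector $\eta$ has density $G_{1+\tau_N}$. So $|\eta|\le1$ with conditional probability at least $c_0$. By \eqref{eq:hel} and \eqref{eq:couple},
\begin{equation}\label{eq:back}
c_0\langle f\rangle\le\sum_j\iint_{|\eta|\le1}f_{j+N}(y)\,\pi_{j,N}\le2\big\langle\EE\big[f_{j+N}(y)\one_{|\eta|\le1}\big]\big\rangle+CQ .
\end{equation}
If $w\le w_0$, then $p\le2g\le C_02^{N(d-n)/2}$ outside a set of $p$-measure at most $12\ep$. Outside this set and for $|\eta|\le1$, \eqref{eq:theta} gives $\theta_{j+N}(y)\le C_02^{N(s-n)/2}\theta_j(x)$. Hence, at every point,
$$
\EE\big[f_{j+N}(y)\one_{|\eta|\le1}\big]\le C_02^{-N\kappa/8}f+C\chi+Cw .
$$
For $N$ large, the first term is absorbed in the left side of \eqref{eq:back}.
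\end{proof}

From now on $N$ is fixed. It remains to measure how far $\rho_{j,x}$ extends in the normal directions. The Hellinger distance does not do this directly, as it hardly sees a small mass lying close to the plane. Such a mass is detected at later scales. With $k=1$ again, set $v=\Pi(\xi-\bar\xi)$ and
$$
\alpha=\EE\,\frac{|v|^2}{(1+|v|^2)^2}.
$$
We shall use that, for all $b\ge0$,
\begin{equation}\label{eq:tail}
\EE\min(1,b^2|\eta-\bar\xi|^2)+\EE\min(1,b^2|\xi-\bar\xi|^2)\le C(b^2+w).
\end{equation}
This is trivial if $\Delta\ge1/4$. Otherwise $H^{-1}\le4I$, and the bound for $\eta$ follows from \eqref{eq:eps} and \eqref{eq:hel}. The bound for $\xi=\eta-Z$ follows in turn.

\begin{lemma}\label{lemma:alpha}
We have $\langle\alpha\rangle\le CQ$.
\end{lemma}

\begin{proof}
Let $\varphi(v)=|v|^2/(1+|v|^2)$ and $\Phi=\EE\,\varphi(v)$. We first check that
\begin{equation}\label{eq:Phi}
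\Phi^2\le Cw .
\end{equation}
Let $\omega$ be in the range of $\Pi$ with $|\omega|\le1$, so that $\omega\cdot\Sigma\omega\le C\Delta$. Comparing the characteristic functions of $p_{j,1,x}$ and $\N(\bar\xi,\Sigma+I)$ at $\omega$, we find $\EE(1-\cos\omega\cdot v)\le C(\sqrt\ep+\Delta)$. The average of $1-\cos\omega\cdot v$ over these $\omega$ is at least $c\,\varphi(v)$, whence \eqref{eq:Phi}.

Let $v'=\Pi'(\xi'-\bar\xi')$. By Lemma \ref{lemma:bayes}, $\EE\,\varphi(v')=P_1\Phi$. From the definitions of $\xi'$ and $\hat\xi$, we have $v'=\sqrt2\,v+D$ with
$$
D=(\Pi'-\Pi)(\xi'-\bar\xi')+\Pi(\hat\xi-\bar\xi')-\sqrt2\,\Pi(I-H)(\eta-\bar\xi).
$$
For the first term we use \eqref{eq:tail} at $(j+1,y)$, conditionally on $\eta$, and then \eqref{eq:rot}. For the second we use Lemma \ref{lemma:next}. For the third we use \eqref{eq:tail} and $\|\Pi(I-H)\|\le\Delta$. This gives $\EE\min(1,|D|^2)\le C(w+P_1w)$.

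Now $\varphi(\sqrt2\,v)-\varphi(v)\ge\frac12|v|^2(1+|v|^2)^{-2}$ and $|\nabla\varphi(\sqrt2\,v)|\le C|v|(1+|v|^2)^{-1}$. Moreover $\varphi$ and its second derivatives are bounded. Hence
$$
\varphi(v')\ge\varphi(v)+\frac14\,\frac{|v|^2}{(1+|v|^2)^2}-C\min(1,|D|^2),
$$
and $\frac14\alpha\le P_1\Phi-\Phi+C(w+P_1w)$. Integrate against $m_j$. By the second inequality in \eqref{eq:hel},
$$
\int(P_1\Phi)_j\,m_j\le\int(\Phi_{j+1}+\Phi_{j+1}^2)\,m_{j+1}+2h_j^2,
$$
where $h_j$ is the distance in \eqref{eq:couple} for $k=1$. The terms in $\Phi$ telescope, and those in $\Phi^2$ are summable by \eqref{eq:Phi} and Lemma \ref{lemma:w}.
\end{proof}

\medskip

We now return to the four measures and finish the proof. Suppose that $|S|\le r_j$ and $|x_1-X_1|\le r_j$. If also $|x_2-X_2|\le r_j$ and $|x_3-X_3|\le r_j$, then $x_4=-x_1-x_2-x_3$ satisfies $|x_4-X_4|\le4r_j$. Therefore
$$
\int\prod_i\big(G_{t_j}(x_i-X_i)\one_{|x_i-X_i|\le4r_j}\big)\,dx_2\,dx_3\ge c\,r_j^{-2d}.
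$$
Insert this in \eqref{eq:four} and set $\xi_i=(X_i-x_i)/r_j$, so that $S=r_j\sum\xi_i$. Since $r_j^{d-s}\prod_iu_j^i=M_j\prod_i\vartheta^i$, the left side of \eqref{eq:four} is at most
$$
C\sum_j\int_\V W_j\,M_j,\qquad
W_j(x)=\prod_i\vartheta^i\int_{|\xi_i|\le4}\Big|\Pi_j^*(x_1)\sum_i\xi_i\Big|^2\prod_id\rho^i_{j,x_i}(\xi_i).
$$
Write $\delta=\delta_{j,N}(x)$ and $\mathsf w=\delta+\sum_iw^i$. We claim that
\begin{equation}\label{eq:claim}
W_j\le C\Big(\vartheta^1\one_{n^1\ne s}+\mathsf w+\sum_i\alpha^i\Big).
\end{equation}
The theorem follows from this, \eqref{eq:delta} and Lemmas \ref{lemma:w}, \ref{lemma:dim} and \ref{lemma:alpha}, which hold for each of the four marginals.

As $W_j\le C\vartheta^1\le C$, we may assume in proving \eqref{eq:claim} that $\mathsf w$ is small and that $n^1=s$. Then $s$ is an integer and $\Pi_j^*(x_1)=\Pi^1$.

By \eqref{eq:common}, \eqref{eq:epsdelta} and convolution with $G_{1-\tau_N}$, the Gaussian $\N(\bar\xi^i,(H^i)^{-1})$ is within $C\sqrt\delta$ of $\N(a_i,\Gamma+(1-\tau_N)I)$. Since $I\le(H^i)^{-1}\le4I$, \eqref{eq:gauss} gives $\|H^i-H^1\|+|\sum_l\bar\xi^l|\le C\sqrt\delta$. Hence $\|\Pi^i-\Pi^1\|^2\le C\mathsf w$. With $v_i=\Pi^i(\xi_i-\bar\xi^i)$, write
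$$
\Pi^1\sum_i\xi_i=\sum_iv_i+\sum_i(\Pi^1-\Pi^i)(\xi_i-\bar\xi^i)+\Pi^1\sum_i\bar\xi^i .
$$
For $|\xi_i|\le4$ we have $|v_i|\le|\xi_i-\bar\xi^i|\le4+|\bar\xi^i|$. Thus the integral in $W_j$ is at most
$$
C\sum_i(1+|\bar\xi^i|)^4(\alpha^i+\mathsf w).
$$
It only remains to see that $\vartheta^i(1+|\bar\xi^i|)^4\le C$. By \eqref{eq:tail}, as $w^i$ is small, there is a constant $L$ such that $\rho^i_{j,x_i}(B(\bar\xi^i,L))\ge1/2$. By the definition of $\rho^i_{j,x_i}$ and the growth condition, this mass is at most
$$
(\theta^i)^{-1}L^s\exp\big(-\tfrac12(|\bar\xi^i|-L)_+^2\big).
$$
So $\theta^i\le C\exp(-c|\bar\xi^i|^2)$. This proves \eqref{eq:claim} and Theorem \ref{theor:four}. \qed

\begin{remark}\label{rem:sharp}
The gauge $r^s$ cannot be changed, either in the hypothesis or in the conclusion. Take $d=1$ and $0<s<1$. Let $E$ be the set of numbers in $[0,1]$ whose binary digits vanish outside the blocks $(a_k,b_k]$, where $0=a_1<b_1<a_2<\cdots$. Let $\phi(l)$ be the number of free digits among the first $l$. The natural measure on $E$ gives mass at most $C2^{-\phi(l)}$ to intervals of length $2^{-l}$. The set $E+E$ is covered by $2^{\phi(a_k)+k}$ intervals of length $2^{1-a_k}$. We may take each $b_k$ as large as we please.

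With $a_k=\lfloor\phi(b_{k-1})/s\rfloor$ we have $\HH^s(E)>0$, while $E+E$ is null for any prescribed gauge $g(r)=o(r^s)$. With $a_k=\lfloor(\phi(b_{k-1})+2k)/s\rfloor$ we have $\HH^s(E+E)=0$, while $E$ has positive measure for any prescribed gauge $g$ with $g(r)/r^s\to\infty$. In the second case, for $s=1/2$, the planar set $E\times E$ has dimension $1$, and its sum with itself has zero length and is removable.
\end{remark}

\end{document}
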